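\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\T}{\mathsf T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\per}{\operatorname{per}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title{Average-Case Hardness of Exact Boson Sampling\\ and Random Circuit Sampling}
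\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that exact boson sampling is classically hard on average. If a
polynomial time classical algorithm reproduces the output law of $n$ photons in
$m\ge n^{1+\gamma}$ modes up to a constant factor, for four fifths of Haar
random interferometers, then the polynomial hierarchy collapses. When
$m\ge n^2$, an additional total variation error of order $\exp(-n^\gamma)$ is
allowed. We also prove hardness of exact sampling for random circuits on a square
grid of $N$ qubits, at every depth from four on, with success fraction
$1-N^{-\gamma}$. No further conjecture is assumed. The best earlier result
required a success fraction exponentially close to one. The proof uses a
conditional Gaussian representation and a bilinear kernel to bound an inverse
moment of the conditional variance at exponentially small radii. This bound lets
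us hide an outcome of nearly zero amplitude in a random instance. Locating such
outcomes turns coarse probability estimates into exponentially accurate ones.
\end{abstract}

\section{Introduction}

Average-case hardness asserts that a task is difficult on most instances drawn
from a given distribution. Sampling experiments need this form of hardness
because their instances are random: a Haar distributed interferometer in boson
sampling \cite{AA}, and independent Haar distributed gates in random circuit
sampling \cite{BFNV}. A classical algorithm that samples exactly, or up to a
constant factor, on \emph{every} instance would collapse the polynomial
hierarchy \cite{TD,BJS,AA}. Whether this is also true of an algorithm that works
on \emph{most} instances has remained open.

The gap is one of precision. Stockmeyer's method \cite{St} turns a sampler into
estimates of output probabilities with inverse polynomial relative error. The
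known reductions from the worst case to the average case use interpolation and
need exponentially small error \cite{AA,BFNV,Mo,BDFH}. The
permanent-of-Gaussians conjecture \cite{AA} states that the coarser estimates are
already $\#\mathsf P$-hard, and it is unproved.

The closest earlier result is due to Bouland, Datta, Fefferman, and Hern\'andez
\cite{BDFH}. They gave the first average-case theorem for sampling with
multiplicative error, in the real Gaussian setting of boson sampling. Their
sampler must succeed with probability exponentially close to one. They assumed an
anticoncentration conjecture, which Koehler and Leung have since proved
\cite{KL}, and they raised the possibility of obtaining average-case sampling
hardness without the permanent-of-Gaussians conjecture. We know of no earlier
theorem of this kind for random circuits.

Recent work on anticoncentration supplies our tool. Second moment bounds such as
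\cite{Mh} concern probabilities near their mean. Koehler and Leung for permanents
\cite{KL}, and Zhao for Gram hafnians \cite{Zh}, obtain small ball bounds with
the optimal power of the radius at every radius; see also \cite{Pa,Zh2}. In
Zhao's argument, exposing one column makes the amplitude conditionally Gaussian.
Exposing a second leaves a bilinear form, whose Gaussian kernel and matching
structure control an inverse moment of the conditional variance. The usual
hardness arguments need such bounds only at polynomially small radii.

We apply this mechanism at exponentially small radii and show that exact sampling
is hard on average in both models.

The reduction searches for \emph{dark} outcomes, whose amplitude is nearly zero.
An amplitude is linear in the setting of one output, so constant factor estimates
of its modulus locate its zero at the rate of one binary digit per step. The
position of the zero is a ratio of two amplitudes, which thereby becomes known
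accurately enough for interpolation. The obstacle is that late queries lie in an
event of exponentially small probability, on which the sampler might always fail.
The sampler, however, sees only the instance and not the outcome we ask about,
and a typical instance has many dark outcomes of its own. A second moment
calculation controls the effect of planting one more. Pairs of overlapping
outcomes contribute an inverse moment of the conditional variance, and the two
column exposure bounds it.

The kernel in Section~\ref{sec:kernel} is a complex form of
\cite[Lemma~4.1]{Zh}, which originates in \cite{KL}. Those papers go on to a
coordinate compression that averages over a Gaussian background. Our background
is fixed, so we finish with a deterministic consequence of the matching
structure. Compression enters through the theorem of \cite{KL} when additive
error is allowed. Searching for a zero of the permanent is the device of the
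worst-case theorem in \cite{AA}. Placing a small hard instance inside a large
random one is the dilution of \cite{BDFH}, and rational paths of unitaries were
introduced in \cite{Mo}. Comparisons of planted and unplanted instances are
familiar from subset sum and constraint satisfaction \cite{IN,AC}.

Section~\ref{sec:results} states the results. Sections~\ref{sec:kernel}--\ref{sec:zoom}
treat a general multilinear amplitude, and Sections~\ref{sec:boson}
and~\ref{sec:circuit} treat the two models. The appendices contain two Haar
estimates and the passage to finite precision.

\section{Main results}\label{sec:results}

Vectors are columns, ${}^\T$ is the transpose, and $\norm\cdot$ is the Euclidean
or Frobenius norm. Gaussian variables are standard circular complex Gaussians.
The number of modes and the depth are polynomially bounded functions, computable
in polynomial time. Constants $C$ may depend on these functions and on the fixed
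parameters $\lambda,\gamma$.

A \emph{sampler} is a classical randomized algorithm that halts in polynomial
time on every input and every random seed. It receives an instance $U$ whose
entries are rounded to $b$ binary places, where $b$ is any polynomial of its
choice. Let $q_U$ be its output law and $p_U$ the ideal law. For $\lambda\ge1$
put
\[
 e_U(S)=\operatorname{dist}\bigl(q_U(S),\,[p_U(S)/\lambda,\ \lambda p_U(S)]\bigr).
\]
We call $U$ \emph{$(\lambda,\delta)$-good} if $\sum_Se_U(S)\le\delta$. The case
$\delta=0$ is sampling with multiplicative error, which includes exact sampling.
The case $\lambda=1$ is total variation error at most $\delta/2$.

In boson sampling, $U\in U(m)$ and one photon enters each of the first $n$ modes.
For $R\subseteq[m]$, let $U_R$ be the submatrix with rows $R$ and the first $n$
columns. A collision free outcome is a set $S$ of $n$ modes, and
$p_U(S)=|\per U_S|^2$. We use no other outcomes.

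\begin{theorem}[Average-case hardness of boson sampling]\label{thm:boson}
Fix $\lambda\ge1$ and $0<\gamma\le1$, and let $m\ge n^{1+\gamma}$. Put
$\delta_n=\exp(-n^\gamma)$ if $m\ge n^2$, and $\delta_n=0$ otherwise. Suppose
that for some sampler and all large $n$, a Haar distributed $U\in U(m)$ is
$(\lambda,\delta_n)$-good with probability at least $4/5$. Then
$\mathsf P^{\#\mathsf P}\subseteq\mathsf{BPP}^{\mathsf{NP}}$, and the polynomial
hierarchy collapses to its third level.
\end{theorem}

\begin{proof}
Section~\ref{sec:boson} proves the inclusion. The collapse follows from Toda's
theorem \cite{To} and $\mathsf{BPP}^{\mathsf{NP}}\subseteq\Sigma_3^{\mathsf P}$
\cite{La}.
\end{proof}

\begin{remark}[Scope of the error]
The theorem does not cover inverse polynomial total variation error. Such a
sampler may ignore all the dark outcomes that we use. That problem and the
permanent-of-Gaussians conjecture remain open.
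\end{remark}

\begin{corollary}[High precision sampling]
Let $m\ge n^2$. Unless the polynomial hierarchy collapses, no classical algorithm
running in time polynomial in $n$ and $\log(1/\delta)$ samples within total
variation distance $\delta$ for four fifths of Haar random interferometers.
\end{corollary}

\begin{proof}
Take $\delta=e^{-n}/2$ and apply Theorem~\ref{thm:boson} with
$\lambda=\gamma=1$.
\end{proof}

\subsection{The circuit model and earlier bounds}

Place $N=\ell^2$ qubits on an $\ell\times\ell$ grid. Split the grid edges into
the four matchings given by direction and parity, and use these cyclically as
layers. Each edge of each layer carries an independent Haar gate from $U(4)$. The
instance $U$ is the list of gates, and $p_U(S)=|\langle S|U|0^N\rangle|^2$ for
$S\in\{0,1\}^N$.

\begin{theorem}[Average-case hardness of circuit sampling]\label{thm:circuit}
Fix $\lambda\ge1$ and $0<\gamma\le1$, and let the depth be at least four. Suppose
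that for some sampler and all large $\ell$, the random circuit is
$(\lambda,0)$-good with probability at least $1-N^{-\gamma}$. Then
$\mathsf P^{\#\mathsf P}\subseteq\mathsf{BPP}^{\mathsf{NP}}$, and the polynomial
hierarchy collapses to its third level.
\end{theorem}

\begin{proof}
Section~\ref{sec:circuit} proves the inclusion, and the collapse follows as
above.
\end{proof}

\begin{table}[ht]
\centering\small
\caption{Samplers excluded unless the polynomial hierarchy collapses. A smaller
success fraction gives a stronger statement.}
\begin{tabular}{@{}llll@{}}
\toprule
Result & Model & Error & Success fraction\\
\midrule
\cite{TD,AA} & circuits, bosons & multiplicative & $1$\\
\cite{BDFH} with \cite{KL} & bosons, real case & multiplicative & exponentially close to $1$\\
Theorem~\ref{thm:boson} & bosons & multiplicative, plus $\delta_n$ & $4/5$\\
Theorem~\ref{thm:circuit} & circuits & multiplicative & $1-N^{-\gamma}$\\
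\bottomrule
\end{tabular}
\end{table}

\section{Conditional Gaussians and the bilinear kernel}\label{sec:kernel}

Let $L\ge4$ and $K\ge2$, and let $T:(\C^L)^K\to\C$ be a nonzero multilinear form.
We call its arguments \emph{slots}. Let $a=(a_1,\ldots,a_K)$ have independent
Gaussian entries. Expansion in the first slot gives $T(a)=a_1^\T c$ with cofactor
vector $c=T(\,\cdot\,,a_2,\ldots,a_K)$. Put $V=\norm c^2$, which is positive
almost surely. Given $a_2,\ldots,a_K$, the amplitude $T(a)$ is a centered
Gaussian of variance $V$. The dark event at radius $r$ therefore satisfies
\begin{equation}\label{eq:dark}
 \D_r:=\{|T(a)|\le r\sqrt V\},\qquad
 \Pp\{\D_r\mid a_2,\ldots,a_K\}=1-e^{-r^2}\le r^2.
\end{equation}

Exposing a second slot $i\ge2$ gives $T(a)=a_1^\T M_ia_i$ and $c=M_ia_i$, where
the matrix $M_i$ depends on neither $a_1$ nor $a_i$. For a nonzero matrix $M$
with singular values $s_1\ge s_2\ge\cdots$, put
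\[
 \kappa(M)=\norm M^{-4}\sum_{j<l}s_j^2s_l^2\le\frac12.
\]
The sum is the squared norm of the exterior square $\wedge^2M$, that is, the sum
of the squared moduli of all $2\times2$ minors.

\begin{lemma}[Bilinear Gaussian kernel]\label{lem:kernel}
Let $\norm M=1$ and $\kappa=\kappa(M)>0$, and let $x,y$ be independent Gaussian
vectors. For $\tau\ge0$,
\begin{equation}\label{eq:kernel}
 \E e^{2\mathrm i\sqrt\tau\operatorname{Re}x^\T My}
 =\E e^{-\tau\norm{M^\T x}^2}
 =\det(I+\tau MM^*)^{-1}\le\frac1{1+\kappa\tau^2}.
\end{equation}
Consequently, for $0<\eps\le1/2$,
\begin{equation}\label{eq:inverse}
 \E\bigl(\norm{M^\T x}^2+\eps^2\bigr)^{-2}\le C\kappa^{-1}\log(1/\eps).
\end{equation}
\end{lemma}

\begin{proof}
Integration in $y$ gives the first equality. The variable $\norm{M^\T x}^2$ is a
sum of independent exponential variables with means $s_j^2$, which gives the
second. The inequality follows by expanding $\prod_j(1+\tau s_j^2)$. Since
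$v^{-2}=\int_0^\infty\tau e^{-\tau v}\,d\tau$, the left side of
\eqref{eq:inverse} is at most
\[
 \int_0^\infty\frac{\tau e^{-\tau\eps^2}}{1+\kappa\tau^2}\,d\tau
 \le\frac12+\frac1\kappa\int_1^\infty e^{-\tau\eps^2}\,\frac{d\tau}\tau
 \le\frac12+\frac{2\log(1/\eps)+1}\kappa.\qedhere
\]
\end{proof}

\begin{lemma}[Exposed pair estimate]\label{lem:pair}
If $\kappa(M)>0$, $0<\eps\le1/2$, and $r\ge\eps$, then
\[
 \E_x\Bigl[\bigl(r^{-2}\,\Pp_y\{|x^\T My|\le r\norm{My}\}\bigr)^2\Bigr]
 \le C\kappa(M)^{-1}\log(1/\eps).
\]
\end{lemma}

\begin{proof}
Assume $\norm M=1$. Fix $x$, and put $w=M^\T x$ and $u=\norm w$. Write
$y=\xi\bar w/u+y'$, where $w^\T y'=0$ and the Gaussian scalar $\xi$ is
independent of $y'$. Then $x^\T My=\xi u$ and $\norm{My}\le|\xi|+\norm{My'}$. If
$u\ge2r$, the event implies $|\xi|\le2r\norm{My'}/u$. Its probability is then at
most $4r^2\E\norm{My'}^2/u^2\le4r^2/u^2$. If $u<2r$, that bound is trivial. Hence
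\[
 r^{-2}\,\Pp_y\{|x^\T My|\le r\norm{My}\}
 \le\min\{r^{-2},4u^{-2}\}\le\frac8{u^2+\eps^2},
\]
and \eqref{eq:inverse} finishes the proof.
\end{proof}

\section{Hiding a dark outcome}\label{sec:hiding}

Write $O[j]$ for row $j$ of a matrix $O$, viewed as a column. Given $a$, we
\emph{plant} it as follows. Choose $\iota$ uniformly in $[L]^K$, and then choose
independent Haar matrices $O_i\in U(L)$ conditioned on
$O_i[\iota_i]=a_i/\norm{a_i}$. When $a$ is Gaussian, $O=(O_1,\ldots,O_K)$ is Haar
distributed and independent of $\iota$ and of the norms $\norm{a_i}$.

For a bounded function $f(a)$, let $\bar f$ be its average over those norms, and
put
\[
 \LL_f(O)=L^{-K}\sum_{\iota\in[L]^K}\bar f\bigl(O_1[\iota_1],\ldots,O_K[\iota_K]\bigr).
\]
Conditioning on $O$ shows that, for bounded $g$,
\begin{equation}\label{eq:plant}
 \E[f(a)g(O)]=\E[\LL_f(O)g(O)].
\end{equation}
Put $\vartheta=2/L$, and for $J\subseteq[K]$ write
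$f_J=\E[f\mid a_i,\ i\in J]$.

\begin{lemma}[Averaging over random bases]\label{lem:bases}
Let $J$ contain each index independently with probability $\vartheta$. For
bounded real $f$,
\[
 \Var\LL_f\le\E_J\bigl[\mathbf 1_{J\ne\varnothing}\,\E f_J^2\bigr].
\]
\end{lemma}

\begin{proof}
On $L^2$ of the unit sphere of $\C^L$, let $\Pi$ be the projection onto
constants, and let $R\varphi(v)$ be the average of $\varphi$ over unit vectors
orthogonal to $v$. The self-adjoint operator $R$ annihilates the orthogonal
complement of the phase invariant functions. On phase invariant functions, its
eigenvalues are the values of the zonal spherical functions of complex projective
space at a pair of orthogonal lines. These are \cite[Chapter~V, \S4]{He}
\[
 \frac{P_j^{(L-2,0)}(-1)}{P_j^{(L-2,0)}(1)}=(-1)^j\binom{j+L-2}{j}^{-1},
 \qquad j\ge0,
\]
where $P_j^{(L-2,0)}$ is a Jacobi polynomial and $j=0$ corresponds to constants.
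Thus $R$ has norm at most $1/(L-1)$ on functions of mean zero, and
\[
 0\le A:=L^{-1}I+(1-L^{-1})R\le\vartheta I+(1-\vartheta)\Pi.
\]
Two independent uniform indices select the same row of $O_i$ with probability
$1/L$, and a uniform orthogonal pair otherwise. Therefore
\[
 \E\LL_f^2=\langle\bar f,A^{\otimes K}\bar f\rangle
 \le\langle\bar f,(\vartheta I+(1-\vartheta)\Pi)^{\otimes K}\bar f\rangle
 \le\E_J\E f_J^2.
\]
The last step expands the tensor product and applies Jensen's inequality to the
norms. The term $J=\varnothing$ is at most $(\E f)^2=(\E\LL_f)^2$.
\end{proof}

\begin{proposition}[Variance of a planted dark event]\label{prop:variance}
Let $0<\eps\le1/2$, $r\ge\eps$, and $\kappa_2,\ldots,\kappa_K>0$. Let $\B$ be any
event on which $\kappa(M_i)\ge\kappa_i$ for all $i\ge2$, and put
$f=r^{-2}\mathbf 1_{\B\cap\D_r}$. Then $\E f\le1$ and
\begin{equation}\label{eq:sigma}
 \Var\LL_f\le\sigma^2:=\min\{1,K\vartheta\}
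 +C\log(1/\eps)\sum_{i=2}^K\frac{\vartheta^{i-1}}{\kappa_i}
 +\vartheta^K\eps^{-2}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:dark}, $f_J\le1$ whenever $1\notin J$. This gives $\E f\le1$, and
the nonempty sets of this kind contribute at most $\min\{1,K\vartheta\}$ in
Lemma~\ref{lem:bases}.

Suppose that $i\ge2$ is the first index missing from $J$, which has probability
at most $\vartheta^{i-1}$. Let $\E_i$ integrate over $a_i$ alone. Jensen's
inequality gives $\E f_J^2\le\E(\E_if)^2$. The function $\E_if$ vanishes unless
$\kappa(M_i)\ge\kappa_i$, and it is at most $r^{-2}\E_i\mathbf 1_{\D_r}$.
Conditioning on $M_i$ and applying Lemma~\ref{lem:pair} gives
$\E(\E_if)^2\le C\kappa_i^{-1}\log(1/\eps)$.

Finally, $J=[K]$ has probability $\vartheta^K$, and
$\E f^2\le r^{-2}\le\eps^{-2}$.
\end{proof}

\section{From coarse estimates to accurate ratios}\label{sec:zoom}

From now on $k$ is a large integer, all sizes are polynomial in $k$, and
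\[
 \eps=2^{-k^3},\qquad \mu=\lceil\sqrt{2\lambda}\,\rceil.
\]
In both models an instance $U$ is built from a random background $\omega$ and
matrices $O_1,\ldots,O_K\in U(L)$ acting on disjoint groups of outputs. When $O$
is Haar distributed and independent of $\omega$, the instance has its prescribed
random law. The background defines an almost surely nonzero form $T=T_\omega$.
For each $\iota$ there is an outcome $S_\iota$ with
\[
 p_U(S_\iota)=\bigl|T(O_1[\iota_1],\ldots,O_K[\iota_K])\bigr|^2.
\]

\subsection{Trials}

Stockmeyer's theorem \cite{St} gives a randomized polynomial time algorithm with
an $\mathsf{NP}$ oracle that estimates $q_U(S)$ within a factor $3/2$, with
probability at least $0.99$. A \emph{trial} at $(\omega,a)$ plants $a$, computes
such an estimate $\hat q$ of $q_U(S_\iota)$, and returns
$\sqrt{\hat q}\,\prod_i\norm{a_i}$. If the estimate succeeds and
$e_U(S_\iota)\le\theta$, the returned value lies in
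\begin{equation}\label{eq:trial}
 \bigl[\,|T(a)|/\mu-h,\ \mu|T(a)|+h\,\bigr]
 \quad\text{with}\quad h=\sqrt{2\theta}\,\prod_i\norm{a_i}.
\end{equation}
Call $(\omega,a)$ \emph{reliable} if a trial lands in this interval, with
$h=\eps\sqrt V$ instead, with probability at least $0.51$. At a reliable point,
the median of $Ck$ independent trials lands there with probability at least
$1-2^{-k}$.

\subsection{Locating a zero}

Under the \emph{reference law}, $\omega$ has its prescribed distribution and
$x,y,a_2,\ldots,a_K$ are independent Gaussian vectors, independent of $\omega$.
Abbreviate $T(z)=T_\omega(z,a_2,\ldots,a_K)$.

\begin{proposition}[Accurate ratios]\label{prop:ratio}
Let $\A$ be an event determined by $\omega,a_2,\ldots,a_K$. Suppose that
\begin{equation}\label{eq:thin}
 \Pp\bigl(\A\cap\D_r\cap\{(\omega,a)\text{ is unreliable}\}\bigr)\le\beta r^2
 \qquad\text{for all }r\ge\eps.
\end{equation}
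There is a randomized polynomial time algorithm with an $\mathsf{NP}$ oracle
that, given $\omega,x,y,a_2,\ldots,a_K$, returns $\hat\rho$ with
$|\hat\rho|\le4k$ such that under the reference law
\[
 \Pp\bigl(\A\cap\{|\hat\rho-T(x)/T(y)|>\sqrt\eps\}\bigr)\le C(k^{-2}+k^7\beta).
\]
\end{proposition}

\begin{proof}
Put $\rho=T(x)/T(y)$. The variables $T(x)/\sqrt V$ and $T(y)/\sqrt V$ are
independent Gaussians. Outside an event of probability $3k^{-2}$ we therefore
have
\begin{equation}\label{eq:typical}
 |\rho|\le k,\qquad k^{-1}\sqrt V\le|T(y)|\le k\sqrt V.
\end{equation}
For each fixed $t\in\C$, the vector $z_t=(x-ty)/\sqrt{1+|t|^2}$ is Gaussian, and
\[
 F(t):=\sqrt{1+|t|^2}\,|T(z_t)|=|T(y)|\,|t-\rho|.
\]

Put $t_0=0$, $r_j=k2^{-j}$, and $h_j=r_j/(6\mu^2)$. As long as $r_j>\sqrt\eps$,
query every point $t$ of the lattice $h_j(\mathbb Z+\mathrm i\mathbb Z)$ with
$|t-t_j|\le2r_j$. At each one, estimate $F(t)$ by $\sqrt{1+|t|^2}$ times the
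median of $Ck$ trials at $(\omega,z_t,a_2,\ldots,a_K)$. Let $t_{j+1}$ minimize
the estimate, and return the last point. There are at most $k^3$ stages with at
most $C$ queries each. Every queried point has $|t|\le\sum_j2r_j\le4k$.

Assume \eqref{eq:typical} and $|t_j-\rho|\le r_j$. Suppose also that all points
queried at stage $j$ are reliable and that their medians succeed. The additive
error in $F(t)$ is then at most
\[
 5k\eps\sqrt V\le5k^2\eps|T(y)|\le|T(y)|h_j/\mu,
\]
because $h_j>\sqrt\eps/(6\mu^2)$. Some queried point is within $h_j$ of $\rho$.
Comparing its estimate with that of the minimizer gives
\[
 |t_{j+1}-\rho|\le(\mu^2+2)h_j\le r_{j+1}.
\]
If this happens at every stage, the output is within $\sqrt\eps$ of $\rho$.

It remains to bound the probability of a first unreliable query. At stage $j$
such a point has $|t-\rho|\le3r_j$, so $|T(z_t)|\le3kr_j\sqrt V$. For each
\emph{fixed} lattice point $t$, hypothesis \eqref{eq:thin} bounds the probability
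that $\A$ holds, that this inequality holds, and that the point is unreliable by
$9\beta k^2r_j^2$. There are at most $Ck^2r_j^{-2}$ lattice points with
$|t|\le4k$. A union bound over all of them and all stages gives $Ck^7\beta$, so
the adaptive choice of queries causes no difficulty. The medians contribute
$Ck^32^{-k}$.
\end{proof}

\subsection{Interpolation of a ratio}

\begin{lemma}[Recovery at the origin]\label{lem:interp}
Put $H=2^{k^3/10}$. Let $P,Q$ be polynomials of degree at most $d\le Ck$, with
$Q(0)\ne0$ and $|P|,|Q|\le H|Q(0)|$ on the unit circle. Suppose that at each
$(2d+1)$th root of unity $s_j$ we are given $\rho_j$ with $|\rho_j|\le4k$ and
$|\rho_j-P(s_j)/Q(s_j)|\le\sqrt\eps$. Then $P(0)/Q(0)$ can be computed within
$2^{-k^3/4}$ in polynomial time with an $\mathsf{NP}$ oracle.
\end{lemma}

\begin{proof}
Normalize $Q(0)=1$, so that $|P(s_j)-\rho_jQ(s_j)|\le H\sqrt\eps$. Use the oracle
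to find polynomials $P_1,Q_1$ of degree at most $d$, with coefficients of
polynomial bit length, such that
\[
 Q_1(0)=1,\qquad|Q_1(s_j)|\le2H,\qquad
 |P_1(s_j)-\rho_jQ_1(s_j)|\le2H\sqrt\eps.
\]
A rounding of $(P,Q)$ shows that they exist. At each node,
\[
 |P_1Q-PQ_1|=|(P_1-\rho_jQ_1)Q-(P-\rho_jQ)Q_1|\le4H^2\sqrt\eps.
\]
The value at zero of a polynomial of degree at most $2d$ is its average over the
nodes. Hence $|P_1(0)-P(0)|\le4H^2\sqrt\eps\le2^{-k^3/4}$.
\end{proof}

\section{Boson sampling}\label{sec:boson}

This section proves Theorem~\ref{thm:boson}. Put
\[
 n=\lceil k^{40/\gamma}\rceil,\qquad K=k^3,\qquad L=\lceil n^{1+\gamma/2}\rceil.
\]
For large $k$ we can fix disjoint sets of modes $R_0,R_1,\ldots,R_K$ with
$|R_0|=n-K$ and $|R_i|=L$ for $i\ge1$. The background $\omega$ is a Haar matrix
in $U(m)$. Let $T(a)$ be the permanent of the matrix with rows
$a_i^\T\omega_{R_i}$, $1\le i\le K$, followed by the rows of $\omega_{R_0}$.

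The instance is $U=\pi O\omega$. Here $O_i$ acts on the modes in $R_i$, and $\pi$
is a uniform permutation of all modes, drawn afresh in each trial. The outcome
$S_\iota$ is the image under $\pi$ of the set consisting of $R_0$ and mode
$\iota_i$ of each $R_i$. When $a$ is Gaussian, $U$ is Haar distributed and
$S_\iota$ is an independent uniform $n$-subset of $[m]$.

\subsection{The matching decomposition}

The first $n$ columns of $\omega$ have the law of $G(G^*G)^{-1/2}$, with $G$ an
$m\times n$ Gaussian matrix. For $l\ge n$, the singular values of an $l\times n$
Gaussian matrix are $\sqrt l+O(\sqrt n)$, except with probability $2e^{-n}$
\cite{Ve}. Since $L/n\to\infty$, with probability $1-o(1)$,
\begin{equation}\label{eq:cond}
 \text{all singular values of }\omega_{R_1},\ldots,\omega_{R_K}
 \text{ lie in }\bigl[\tfrac34\sqrt{L/m},\ \tfrac32\sqrt{L/m}\,\bigr].
\end{equation}

\begin{lemma}[The exposed pair is not of rank one]\label{lem:rank}
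Under \eqref{eq:cond}, almost surely $\kappa(M_i)\ge1/(512n)$ for every $i\ge2$.
\end{lemma}

\begin{proof}
Classify the permutations by the columns $j,l$ matched to the two exposed rows.
This gives $M_i=\omega_{R_1}M\omega_{R_i}^\T$. Here $M_{jj}=0$, because the two
rows cannot share a column. For $j\ne l$, the entry $M_{jl}=M_{lj}$ is the
permanent of the other rows with columns $j,l$ deleted. The matrix $M$ is nonzero
almost surely.

By the Takagi factorization, $s_1(M)=|u^\T Mu|$ for some unit vector $u\in\C^n$.
The zero diagonal and the Cauchy--Schwarz inequality give
\[
 s_1^2\le\norm M^2\Bigl(1-\sum_j|u_j|^4\Bigr)\le\norm M^2(1-1/n).
\]
Hence
$2\sum_{j<l}s_j^2s_l^2=\norm M^4-\sum_js_j^4\ge\norm M^2(\norm M^2-s_1^2)\ge\norm M^4/n$,
so $\kappa(M)\ge1/(2n)$. Multiplication on one side by a matrix of condition
number at most two changes $\norm{\wedge^2M}^2/\norm M^4$ by a factor of at most
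$2^4$. There are two such multiplications.
\end{proof}

Under \eqref{eq:cond}, Proposition~\ref{prop:variance} therefore applies to every
event $\B$, with
\begin{equation}\label{eq:sigmab}
 \sigma^2\le\frac{Ck^3n}L+\Bigl(\frac8L\Bigr)^{k^3}\le Ck^{-17}.
\end{equation}

\subsection{Reliability at every radius}

For fixed $\omega$, let $g(O)$ be the probability over $\pi$ that $\pi O\omega$
is good, and put $\bar g=\E_Og$. By hypothesis $\E_\omega\bar g\ge4/5$, so
Markov's inequality gives $\Pp\{\bar g<0.55\}\le4/9$. Let $\mathcal N$ be the
event that $\bar g\ge0.55$ and \eqref{eq:cond} holds. Then
$\Pp(\mathcal N)\ge5/9-o(1)$.

\begin{proposition}[Reliability for bosons]\label{prop:reliable}
There is an event $\A\subseteq\mathcal N$, determined by
$\omega,a_2,\ldots,a_K$, such that $\Pp(\mathcal N\setminus\A)\le Cn^{-\gamma}$
and \eqref{eq:thin} holds with $\beta=Ck^{-17/2}$.
\end{proposition}

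\begin{proof}
Fix $\omega\in\mathcal N$. Let $\B_1=\{a:\E[g(O)\mid a]<\bar g-0.02\}$, and put
$f=r^{-2}\mathbf 1_{\B_1\cap\D_r}$. By \eqref{eq:plant} and the Cauchy--Schwarz
inequality,
\begin{equation}\label{eq:B1}
 0.02\,\E f\le\E[f(a)(\bar g-g(O))]=\E[\LL_f(\bar g-g)]\le\sigma.
\end{equation}
Thus $\Pp(\B_1\cap\D_r\mid\omega)\le50\sigma r^2$. Outside $\B_1$, the instance
in a trial is good with probability at least $0.53$. If $\delta_n=0$, such points
are reliable by \eqref{eq:trial}. We then take $\A=\mathcal N$ and use
\eqref{eq:sigmab}.

Now let $m\ge n^2$, and put $\theta=e^{-n^\gamma/2}/\binom mn$. Since $S_\iota$
is uniform and independent of $U$,
\[
 \Pp\{U\text{ is good and }e_U(S_\iota)>\theta\}
 \le\frac{\delta_n}{\theta\binom mn}=e^{-n^\gamma/2}.
\]
Let $\B_2$ consist of the points $(\omega,a)$ at which this event has conditional
probability above $0.01$, or at which $\norm{a_1}^2>4L$. Then
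\[
 \Pp(\B_2)\le100e^{-n^\gamma/2}+e^{-L}\le k^{-9}\eps^2.
\]
Define
\[
 \A=\mathcal N\cap\Bigl\{V\ge8L\theta\eps^{-2}\prod_{i\ge2}\norm{a_i}^2\Bigr\}.
\]
On $\A\setminus(\B_1\cup\B_2)$, the error $h$ in \eqref{eq:trial} is at most
$\eps\sqrt V$. A trial there succeeds with probability at least
$0.53-0.01-0.01$, so the point is reliable. This proves \eqref{eq:thin}.

Finally, $|T(a)|^2\le V\norm{a_1}^2$, and $|T(a)|^2/\prod_i\norm{a_i}^2$ has the
law of $|\per\omega_{[n]}|^2$. Also $\binom mn\ge m^n/(2\,n!)$ and
$n^\gamma\ge k^{40}$. Hence
\[
 \Pp(\mathcal N\setminus\A)
 \le\Pp\bigl\{|\per\omega_{[n]}|^2\le e^{-n^\gamma/4}n!/m^n\bigr\}
 \le Cn^{-\gamma}
\]
by Lemma~\ref{lem:corner}.
\end{proof}

\subsection{Recovering a permanent}

Let $W,W'$ be $k\times k$ zero-one matrices that differ only in their first row,
with $\per W'\ge1$. We show how to compute $\per W/\per W'$.

Draw $\omega,x,y,a_2,\ldots,a_K$ from the reference law, and return an arbitrary
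answer if \eqref{eq:cond} fails. Pad the rows of $W$ with zeros to obtain
$w_1,\ldots,w_k\in\C^n$, and pad the first row of $W'$ to obtain $w_1'$. Let
$\alpha_i$ be the shortest solution of $\alpha_i^\T\omega_{R_i}=w_i^\T$, and
define $\alpha_1'$ likewise. By \eqref{eq:cond}, these vectors have norm at most
$\sqrt m$. With $\eta=m^{-2}$, put
\[
 P(s)=T(sx+\eta\alpha_1,\ sa_2+\eta\alpha_2,\ldots,sa_k+\eta\alpha_k,\
 a_{k+1},\ldots,a_K).
\]
Define $Q(s)$ in the same way with $sy+\eta\alpha_1'$ in the first slot. Both
polynomials have degree at most $k$.

Let $Y$ consist of the last $n-k$ rows in the definition of $T$. For a set $J$ of
$k$ columns, let $Y_{-J}$ be obtained by deleting them. Then
\[
 P(0)=\eta^k\per W\,\per Y_{-[k]},\qquad Q(0)=\eta^k\per W'\,\per Y_{-[k]}.
\]

We check the size condition of Lemma~\ref{lem:interp}. The law of $Y$ is
invariant under right multiplication by $U(n)$. Its maximal permanents are
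nonzero almost surely, being nontrivial real analytic functions of a Haar matrix,
up to row scaling. If $J$ and $J'$ differ by exchanging one column, linearity in
that column makes the law of $(\per Y_{-J},\per Y_{-J'})$ invariant under $U(2)$.
Their ratio therefore exceeds $t$ in modulus with probability $1/(1+t^2)$. Every
$J$ is joined to $[k]$ by at most $k$ exchanges. Taking $t=n^k$ and a union bound
gives
\[
 \max_J|\per Y_{-J}|\le n^{k^2}|\per Y_{-[k]}|
\]
except with probability $kn^{-k}$. With probability $1-o(1)$, each of the first
$k$ rows has $\ell^1$ norm at most $m^2$ whenever $|s|=1$. Laplace expansion
along these rows then gives
\[
 |P(s)|,\ |Q(s)|\le m^{4k}n^{k^2}|Q(0)|\le H|Q(0)|,
\]
since $\log m=O(\log k)$.

Fix $s$ with $|s|=1$. Given $\omega$, the vectors in $P(s)$ and $Q(s)$ are
independent Gaussians with a mean shift of total norm at most
$\eta\sqrt{(k+1)m}$. Their law is thus within $o(k^{-2})$ of the reference law in
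total variation. Run the algorithm of Proposition~\ref{prop:ratio} at each of the
$2k+1$ nodes. By Proposition~\ref{prop:reliable}, the probability that
$\mathcal N$ holds and some node fails is at most
\[
 Ck\bigl(k^{-2}+k^7\beta+n^{-\gamma}\bigr)=o(1).
\]
Lemma~\ref{lem:interp} therefore gives $\per W/\per W'$ within $2^{-k^3/4}$, with
probability at least $5/9-o(1)$. The median of polynomially many independent runs
has exponentially small failure probability.

To compute the permanent of an arbitrary zero-one matrix $W$, first look for a
perfect matching. If there is none, the permanent is zero. Otherwise permute the
columns so that the diagonal entries are ones. Let $W^{(j)}$ replace the first
$j$ rows by those of the identity matrix. Consecutive matrices differ in one row,
and
\[
 \per W=\prod_{j=1}^k\frac{\per W^{(j-1)}}{\per W^{(j)}}.
\]
Every factor lies in $[1,k!]$, so the accuracy above determines this integer.
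Computing zero-one permanents is $\#\mathsf P$-hard \cite{Va}, which proves
Theorem~\ref{thm:boson}.

\section{Random circuits}\label{sec:circuit}

This section proves Theorem~\ref{thm:circuit}. Take $\ell=\lceil
k^{27/\gamma}\rceil$. The matrices $O_1,\ldots,O_K$ are the gates of the last
layer, so $L=4$, $\vartheta=1/2$, and $K\ge2k^3$. Let $O_1$ be a gate nearest the
center of the grid, and order the rest by their distance from it. The background
consists of all other gates. The form $T(a)$ is the amplitude obtained by
contracting $a_i\in\C^4$ with the two wires entering $O_i$. Qubits not touched by
the last layer are projected onto $0$. This form is nonzero almost surely,
because it is real analytic in the gates and nonzero at the identity circuit.

\subsection{Inserting a network}

View the amplitude as a tensor network whose vertices are the background gates
and the slots. It is multilinear in the vertex tensors, which may be arbitrary.
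Let $\Gamma$ be a set of vertices, and let $E$ be a set of wires with both ends
in $\Gamma$. Call a leg of a vertex in $\Gamma$ \emph{external} if it is not part
of a wire in $E$. Fix all tensors outside $\Gamma$. As a multilinear form in the
tensors on $\Gamma$, the amplitude has coefficient tensor
\begin{equation}\label{eq:factor}
 \Bigl(\bigotimes_{e\in E}I_2\Bigr)\otimes\Phi,
\end{equation}
where $\Phi$ is a tensor on the external legs. Almost surely $\Phi\ne0$.

In particular, suppose that each tensor on $\Gamma$ is a product of a tensor on
its $E$-legs and of vectors $v_l\in\C^2$ on its external legs. The amplitude is
then $\Phi(v)$ times the contraction of the inserted network on $(\Gamma,E)$.

\begin{lemma}[The exposed pair in a circuit]\label{lem:path}
There is an absolute constant $C_0$ such that
$\E\kappa(M_i)^{-1/16}\le C_0^{\sqrt i}$ for $2\le i\le K$.
\end{lemma}

\begin{proof}
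Slot $i$ is within grid distance $C\sqrt i$ of slot $1$. Each grid edge carries
one gate in the last four layers, and two of these gates that share a qubit are
joined by at most three wires. Thus the two slots are joined by a path of length
$r\le C\sqrt i$ in the network. Take $(\Gamma,E)$ to be this path, and condition
on everything outside it. Since $\kappa$ is invariant under scaling, a slot in
the interior of the path may be replaced by the first row of a Haar gate.

Let $\phi$ be an entry of $\Phi$ of largest modulus. By \eqref{eq:factor},
$\norm{M_i}\le C^r|\phi|$ for all unitary choices of the interior gates. Now
insert at each interior vertex the identity along the path, and on its external
legs the basis vectors that select $\phi$. Then $M_i$ has a $2\times2$ submatrix
equal to $\phi I_2$. The determinant $F$ of this submatrix is a polynomial of
degree at most two in each interior gate. It has at most $C^r$ monomials and
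takes the value $\phi^2$ at a point with zero-one coordinates. One of its
coefficients therefore has modulus at least $C^{-r}|\phi|^2$. Using
$\kappa(M_i)\ge|F|^2/\norm{M_i}^4$ and Lemma~\ref{lem:negative},
\[
 \E\kappa(M_i)^{-1/16}\le C^r|\phi|^{1/4}\,\E|F|^{-1/8}\le C^r,
\]
with $C$ increasing from one occurrence to the next.
\end{proof}

\subsection{Reliability at every radius}

Put $\kappa_i=(k^2(2C_0)^{\sqrt i})^{-16}$ and
$\A=\{\kappa(M_i)\ge\kappa_i\text{ for all }i\ge2\}$. This event does not depend
on $a_1$. Markov's inequality gives
\[
 \Pp(\A^c)\le k^{-2}\sum_i2^{-\sqrt i}\le Ck^{-2}.
\]
The series $\sum_i2^{-i}(2C_0)^{16\sqrt i}$ converges, and
$2^{-K}\eps^{-2}\le1$. Hence \eqref{eq:sigma} gives $\sigma^2\le Ck^{35}$.

Let $f$ be $r^{-2}$ times the indicator of the event in \eqref{eq:thin}. By
\eqref{eq:trial}, at an unreliable point the instance in a trial fails to be good
with probability at least $0.48$. Apply \eqref{eq:plant} and
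Proposition~\ref{prop:variance} conditionally on $\omega$, and then the
Cauchy--Schwarz inequality. This gives
\[
 0.48\,\E f\le\E\bigl[\LL_f\mathbf 1_{\{U\text{ is not good}\}}\bigr]
 \le\sqrt{(1+\sigma^2)N^{-\gamma}}\le Ck^{-9}.
\]
So \eqref{eq:thin} holds with $\beta=Ck^{-9}$. Under the reference law, the
algorithm of Proposition~\ref{prop:ratio} fails with probability at most
$Ck^{-2}$.

\subsection{Recovering a counting problem}

Consider a Boolean formula with $\nu$ variables and $Z$ satisfying assignments.
Convert it to a planar circuit with vertices of degree at most three, replacing
crossings by the standard exclusive-or gadget \cite{Mc}. Draw this circuit as a
subgraph of a grid of polynomial size. Route its output, through a vertex of
degree two, to the grid edge of slot $1$, leaving the other end of that edge
unused. Give each logical gate, copying vertex, and wire vertex the indicator
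tensor of its truth table. Give each variable the tensor $(1,1)$. The contraction
of this network is the vector $(2^\nu-Z,Z)$ on the output edge.

This network fits into the last four layers. A qubit of the drawing has at most
three used edges, and it meets their gates at different times. Place its tensor
at the middle one of these gates, or at the first if there are fewer than three.
Carry the remaining legs backward or forward along the wires of that qubit. At
the gate of a used edge, join the legs coming from its two qubits. This defines
$(\Gamma,E)$ and vertex tensors with entries of modulus at most two. Slot $1$ has
a single $E$-leg, which carries the output. Choose $k$, polynomial in the length
of the formula, larger than $\nu$, $|\Gamma|$, and the diameter of the drawing.

Put independent uniform unit vectors $v_l$ on the external legs, and call the
resulting vertex tensors $w_u$. Their norms are at most eight. At slot $1$, use
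$(0,1)$ on the $E$-leg to define $w_1$, and $(1,1)$ to define $w_1'$. The two
amplitudes are $Z\Phi(v)$ and $2^\nu\Phi(v)$.

We now join these tensors to a random circuit. For a $4\times4$ matrix $X$ of
norm at most $1/2$, define
\[
 \psi_X(g)=(I-XX^*)^{-1/2}(g+X)(I+X^*g)^{-1}(I-X^*X)^{1/2}.
\]
Then $\psi_X(0)=X$. The identity
\[
 (g+X)^*(I-XX^*)^{-1}(g+X)-(I+X^*g)^*(I-X^*X)^{-1}(I+X^*g)=g^*g-I
\]
shows that $\psi_X$ preserves $U(4)$. It depends smoothly on $X$ and is the
identity map at $X=0$. For small $X$ it is therefore a diffeomorphism of $U(4)$
with Jacobian $1+O(\norm X)$, and it moves Haar measure by $O(\norm X)$ in total
variation.

Draw $\omega,x,y,a_2,\ldots,a_K$ from the reference law and put $\eta=k^{-3}$.
Replace each background gate $g_u$ with $u\in\Gamma$ by $\psi_{\eta w_u}(sg_u)$.
Replace each slot vector $a_u$ with $u\in\Gamma\setminus\{1\}$ by
$sa_u+\eta w_u$. Replace $x$ and $y$ by $sx+\eta w_1$ and $sy+\eta w_1'$. For
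fixed $|s|=1$, the resulting data are within $Ck\eta=Ck^{-2}$ of the reference
law.

Multiply each modified gate by the scalar $\det(I+s\eta w_u^*g_u)$, which does
not change the ratio of the two amplitudes. They become polynomials $P(s),Q(s)$
of degree at most $4k$, with
\[
 P(0)=\eta^{|\Gamma|}Z\,\Phi(v),\qquad Q(0)=\eta^{|\Gamma|}2^\nu\Phi(v).
\]
With probability $1-o(1)$, all tensors on $\Gamma$ have norm at most $k$ whenever
$|s|=1$. Since $|E|\le2k$, formula \eqref{eq:factor} then gives
$|P|,|Q|\le(2k)^k\norm\Phi$ on the unit circle.

For a uniform unit vector $v\in\C^2$, the variable $|v_1|^2$ is uniform on
$[0,1]$. Hence every nonzero matrix $A$ with two columns satisfies
\[
 \E\norm{Av}^{-1}\le2/s_1(A)\le2\sqrt2/\norm A.
\]
Iterating over at most $4k$ external legs gives
$\E|\Phi(v)|^{-1}\le64^k/\norm\Phi$. Thus
$|\Phi(v)|\ge k^{-1}64^{-k}\norm\Phi$ with probability at least $1-1/k$, and the
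size condition of Lemma~\ref{lem:interp} holds.

Run the algorithm of Proposition~\ref{prop:ratio} at the $8k+1$ nodes. The total
failure probability is $O(1/k)$. Lemma~\ref{lem:interp} then gives $Z/2^\nu$
within $2^{-k^3/4}$, which determines $Z$. This proves
Theorem~\ref{thm:circuit}.

\section{Discussion}

Theorem~\ref{thm:circuit} is compatible with the efficient approximate simulation
of some shallow random circuits \cite{Na}. Those algorithms have inverse
polynomial total variation error, which gives no control of dark outcomes. The
requirement that a sampler halt in polynomial time on every seed is also used,
through Stockmeyer's theorem. We make no claim about expected polynomial time.

For bosons, the factor $n$ in Lemma~\ref{lem:rank} is the main reason for taking
$m\ge n^{1+\gamma}$. A linear number of modes, a constant failure fraction for
circuits, and the corresponding theorem for Gaussian boson sampling are left
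open.

\appendix

\section{Two Haar estimates}

\begin{lemma}[Negative moments]\label{lem:negative}
Let $g_1,\ldots,g_r$ be independent Haar matrices in $U(4)$. Let $F\ne0$ be a
polynomial in their entries, without conjugates, of degree at most two in each
matrix. If $[F]$ is the largest modulus of a coefficient, then
$\E|F|^{-1/8}\le C^r[F]^{-1/8}$.
\end{lemma}

\begin{proof}
First let $p(z)=c\prod_j(z-z_j)$ have degree at most four, and let $z$ be uniform
on the unit circle. We have $\E|z-z_j|^{-1/2}\le C\max\{1,|z_j|\}^{-1/2}$ and
$[p]\le16|c|\prod_j\max\{1,|z_j|\}$. H\"older's inequality gives
$\E|p|^{-1/8}\le C[p]^{-1/8}$. This bound extends to several variables by
integrating them one at a time, each time keeping the monomial that contains the
largest coefficient.

Every element of $U(4)$ is a product $g(\theta)$ of a fixed sequence of phase
shifts and plane rotations \cite{Re}. If $g$ is Haar distributed and the angles
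are independent and uniform, then $g\,g(\theta)$ is Haar distributed. For $r=1$
and fixed $g$, the function $F(g\,g(\theta))$ is a trigonometric polynomial of
degree at most two in each angle. Its maximum modulus is $\max_{U(4)}|F|$, so one
of its Fourier coefficients has modulus at least $C^{-1}\max_{U(4)}|F|$. A
holomorphic polynomial that vanishes on $U(4)$ is zero, so equivalence of norms
gives $\max_{U(4)}|F|\ge C^{-1}[F]$. The first paragraph now proves the case
$r=1$. Integrating one matrix at a time proves the general case.
\end{proof}

\begin{lemma}[Permanents of Haar corners]\label{lem:corner}
Let $m\ge n^2$ and $n\ge2$, and let $A$ be an $n\times n$ corner of a Haar matrix
in $U(m)$. For fixed $\gamma>0$ and large $n$,
\[
 \Pp\bigl\{|\per A|^2\le e^{-n^\gamma/4}n!/m^n\bigr\}\le Cn^{-\gamma}.
\]
\end{lemma}

\begin{proof}
For an $n\times n$ Gaussian matrix $G$, \cite[Theorem~1.1]{KL} states that
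$\Pp\{|\per G|^2\le t\,n!\}\le Cnt$ for all $t>0$. We transfer this bound by
relative entropy. The density of $A$ on the set of contractions is \cite{Co}
\[
 \pi^{-n^2}\prod_{j=1}^n\frac{(m-j)!}{(m-n-j)!}\,\det(I-A^*A)^{m-2n}.
\]
Use $\log(1-u)\le-u$ in the constant and $\log(1-u)\le-u-u^2/2$ in the
determinant. The log likelihood ratio of $\sqrt mA$ with respect to $G$ is then
at most
\[
 -\frac{n^3}m+2n\tr A^*A-\frac{m-2n}2\tr(A^*A)^2.
\]
The Weingarten formula \cite{Co} gives $\E\tr A^*A=n^2/m$ and
\[
 \E\tr(A^*A)^2=\frac{n^2(2mn-n^2-1)}{m(m^2-1)}\ge\frac{2n^3}{m^2}-\frac{2n^4}{m^3}.
\]
The relative entropy is therefore at most $3n^4/m^2\le3$. By the entropy
inequality, an event of probability $p$ for $G$ has probability at most
$(3+\log2)/\log(1/p)$ for $\sqrt mA$. Take $p\le Cne^{-n^\gamma/4}$.
\end{proof}

\section{Finite precision}

Real data affect the discrete course of the reduction in three places. The first
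two are the normalizing factors in the trials and the constraints in
Lemma~\ref{lem:interp}. Both have constant slack, so rational approximations
suffice. The third is the rounding of the instance given to the sampler.

Under the reference law, the instance in each trial at each fixed lattice point
has its prescribed random law. The real and imaginary parts of its entries have
densities bounded by the matrix dimension. There are $2^{O(k^3)}$ possible
lattice points. Hence, except with probability $o(k^{-2})$, none of these entries
is within $2^{-b-k^4}$ of a rounding boundary. This exceptional event transfers
to each interpolation node by the total variation bounds already used.

It is therefore enough to compute the instances to $b+k^4+1$ binary places. They
are obtained from Gaussian variables by arithmetic, Gram--Schmidt
orthogonalization, matrix inversion, and positive square roots. Except with
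probability $2^{-k^4}$, the matrices involved and their inverses have norm at
most $2^{\operatorname{poly}(k)}$. Polynomial working precision thus reproduces
the queries of the idealized reduction with probability $1-o(1)$.

\end{document}
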